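\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\title[Parabolic approximation beyond shock formation]{Parabolic approximation of a quasilinear wave equation beyond shock formation in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

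\begin{document}

\begin{abstract}
We study the vanishing viscosity limit for the two-dimensional Westervelt equation with an exponential equation of state, on time intervals of any length. We prove that viscous solutions are strongly precompact and that their limits are entropy solutions. We assume that the equation remains non-degenerate and that the Mach number stays below an explicit threshold of order one. No bound on derivatives, no symmetry, and no information about the shocks is required. This gives a counterpart of DiPerna's compactness theorem for an isotropic hyperbolic system in two dimensions. The missing entropies are replaced by nonlocal ones, obtained by minimizing an action of wave fronts. As a consequence, periodic waves within these bounds dissipate their energy at a rate that is independent of the viscosity.
\end{abstract}

\maketitle

\section{Introduction}
We investigate whether parabolic approximations of the quasilinear wave equation
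\begin{equation}\label{inviscid}
\varrho(p)_{tt}-c^2\Delta p=0,\qquad x\in\R^2,
\end{equation}
still converge after shocks have formed. For $\varrho(p)=p-\frac k2p^2$, this is the lossless Westervelt equation of nonlinear acoustics. Kaltenbacher and Nikoli\'c \cite{KN} proved that solutions of its strongly damped version converge linearly in the sound diffusivity $b$. Their argument rests on $H^3$ bounds that are uniform in $b$, so it applies only while the inviscid wave is smooth.

Viscosity is, however, added in simulations of intense ultrasound mainly in order to compute through shocks. Past the first shock, the only uniform estimate available for derivatives is an $L^2$ bound on $\sqrt b\,\nabla p$. Even for waves of bounded amplitude, it does not exclude rapid oscillations that survive as $b\to0^+$. Their weak limit would in general fail to solve \eqref{inviscid}. In one dimension, such oscillations are ruled out by compensated compactness, which uses an infinite family of entropies. In two dimensions there is no such local family. We show that oscillations are nevertheless impossible for the exponential form of the Westervelt equation.

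The paper is organized as follows. Section~\ref{S2} presents the model, earlier work, and our results. Section~\ref{S3} treats a convex minimization problem posed at a fixed time. In Section~\ref{S4}, we bound the growth of its minimum uniformly in the viscosity. Section~\ref{S5} turns this bound into a family of nonlocal entropies, and Section~\ref{S6} uses them to reduce the Young measure. The convergence and decay theorems are proved in Section~\ref{S7}.

\section{Modeling and problem setting}\label{S2}
The Westervelt equation \cite{West,HB} for the acoustic pressure $p$ reads
\begin{equation}\label{West}
\bigl(p-\tfrac k2p^2\bigr)_{tt}-c^2\Delta p-b\Delta p_t=0,\qquad k\neq0 .
\end{equation}
Its derivation treats $p$ and $b$ as small quantities of the same order and discards all terms of third order. We make a particular choice of these terms. Let
\[
\varrho(p)=\frac{1-e^{-kp}}{k}=p-\frac k2p^2+O(p^3),\qquad \alpha(p)=\varrho'(p)=e^{-kp},
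\]
and consider, for $p$ and a rescaled particle velocity $u\in\R^2$, the system
\begin{equation}\label{model}
\varrho(p)_t+c\dv u=\tfrac b2\Delta\varrho(p)+f,\qquad
u_t+c\nabla p=\tfrac b2\Delta u+g .
\end{equation}
This is the standard artificial viscosity approximation of \eqref{inviscid}, with sources $f$ and $g$. Without sources, it gives $(\partial_t-\frac b2\Delta)^2\varrho(p)=c^2\Delta p$, which differs from \eqref{West} by terms of order $p^3$, $bp^2$, and $b^2p$. The energy density $\mathcal E=\int_0^pa\,\alpha(a)\,da+\frac12|u|^2$ is strictly convex in $(\varrho,u)$ and satisfies
\begin{equation}\label{energy}
\mathcal E_t+c\dv(pu)=\tfrac b2\Delta\mathcal E-\tfrac b2\bigl(\alpha|\nabla p|^2+|\nabla u|^2\bigr)+pf+u\cdot g .
\end{equation}
We consider solutions for which, with fixed $0<\underline\alpha\le\overline\alpha$ and $M<1$,
\begin{equation}\label{H}
\underline\alpha\le\alpha(p)\le\overline\alpha,\qquad \tfrac12|ku|\le M\sqrt{\alpha(p)} .
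\end{equation}
The first condition is non-degeneracy in the sense of \cite{KN}, with arbitrary constants. In the second, $\frac12|ku|$ is the acoustic Mach number multiplied by the coefficient of nonlinearity $1+B/2A$.

\subsection{Related literature}
In one dimension, Tartar \cite{Tartar} and DiPerna \cite{DP} proved compactness of uniformly bounded viscous solutions of genuinely nonlinear scalar laws and $2\times2$ systems. Small $BV$ solutions were obtained as viscous limits in \cite{BB} and, for the barotropic Navier--Stokes equations, in \cite{CKV}. Compensated compactness also covers problems that reduce to two independent variables, such as radial flow \cite{CP} and steady planar flow \cite{Mor,CSW}.

For systems in several dimensions, $BV$ estimates fail unless the flux Jacobians commute \cite{Rauch}; see \cite{Chen} for a survey. Convergence is known for given isolated shock fronts \cite{GMWZ}. Recently, Chen, Cheng, Vasseur, and Wang \cite{CCVW} proved uniqueness and stability of weak planar shocks among inviscid limits of two-dimensional Navier--Stokes flows with nearly planar data. For general data, computations for the Euler equations suggest that oscillations can persist \cite{FKMT}. We know of no earlier compactness theorem for an isotropic quasilinear wave equation in more than one dimension under amplitude bounds alone.

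With the exponential law, \eqref{inviscid} is the hyperbolic Boyer--Finley, or dispersionless Toda, equation \cite{BF,Ward}. It also describes the hyperbolic geometric flow on surfaces \cite{KLX}. Manakov and Santini \cite{MS} used its Lax pair to solve the Cauchy problem formally and to describe wave breaking.

\subsection{Main contributions}
Theorem~\ref{main} states that every sequence of irrotational solutions of \eqref{model} satisfying \eqref{H}, with $b\to0^+$ and sources bounded in $L^2_\loc$, has a subsequence such that
\[
(p^{(b)},u^{(b)})\to(p,u)\quad\text{strongly in }L^q_\loc\text{ for all }q<\infty,
\]
and that the limit is an entropy solution. The theorem is local in space and time, so it applies on any domain and under any boundary conditions. Theorem~\ref{decay} deduces decay of periodic waves, uniformly in $b$.

The result has three limitations. The bounds \eqref{H} are assumed and not derived from the data, as is the $L^\infty$ bound in DiPerna's general theorem. The proof needs the exponential law and the viscosity in \eqref{model}, so it does not cover \eqref{West} itself. Finally, we obtain neither uniqueness of the limit nor a rate.

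The underlying observation is the following, in the variables \eqref{sys} below. If a closed curve with normal $\nu$ moves in the direction $-\nu$ at the speed of sound $V^{-1/2}$ in a smooth inviscid solution, then its \emph{action} $\oint(\sqrt V-v\cdot\nu)\,ds$ changes at the constant rate $\pm2\pi$. We minimize a strictly convex version of the action over the level curves of a function $\beta$. The minimizers generate the entropies.

The functions $W$ and $\sigma$ below come from the Hamilton--Jacobi form of the Lax pair in \cite{MS}, taken at complex spectral parameter. Our use of a backward viscous flow is close to the adjoint method \cite{Evans}, and we apply the Gauss--Bonnet theorem to level sets as in \cite{Stern}. The argument of Section~\ref{S6} was suggested by Hopf's rigidity theorem \cite{Hopf}. The passage from compactness to decay is due to Chen and Frid \cite{CF}.

\subsection{Notation and useful inequalities}
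Set $V=\alpha(p)$, $v=ku/2$, $\eps=b/(2c)$, and introduce the \emph{backward} time $\tau=-ct$. Then $U=(V,v)$ solves
\begin{equation}\label{sys}
V_\tau+2\dv v+\eps\Delta V=F_1,\qquad v_\tau+\tfrac12\nabla\log V+\eps\Delta v=F_2,
\end{equation}
where $F=(F_1,F_2)$ consists of multiples of $f$ and $g$. Condition \eqref{H} says that $U$ takes values in the compact convex set
\[
\K=\{\underline\alpha\le V\le\overline\alpha,\ |v|\le M\sqrt V\}.
\]
By \eqref{energy}, $\sqrt\eps\,\nabla U$ is bounded in $L^2_\loc$ whenever $\eps\le1$ and $F$ is bounded in $L^2_\loc$. Constants, including those hidden in $\lesssim$, may depend on $\K$ but not on $U$ or $\eps$. The letter $q$ denotes any finite exponent, and $D_R$ is the disc $\{|x|<R\}$.

For $\xi\in\R^2$, write $r=|\xi|$ and $\nu=\xi/r$, with $\nu=0$ if $\xi=0$. Define $\sigma\ge0$ by $r=\sqrt V\sinh\sigma$, and put
\begin{align*}
W&=\int_0^r\sqrt{V+a^2}\,da=\tfrac V2(\sinh\sigma\cosh\sigma+\sigma), &\omega&=W-v\cdot\xi,\\
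\eta&=rW_r-W=\tfrac V2(\sinh\sigma\cosh\sigma-\sigma), &Q&=\sqrt V(\sigma\cosh\sigma-\sinh\sigma)\,\nu,\\
P&=Q\cdot\xi-\eta\sigma=\frac V4\sum_{j\ge3}(j-2)\frac{(2\sigma)^{2j}}{(2j)!}.
\end{align*}
The function $W$ is convex in $\xi$ and concave in $V$. Moreover, $W_V=\sigma/2$, and $W-r^2/2$ is Lipschitz in $\xi$. Since $M<1$ and $W_{\xi\xi}\ge r/\sqrt{V+r^2}$, we have
\begin{equation}\label{convex}
\omega\gtrsim r+r^2,\qquad
\tfrac12\omega(\xi)+\tfrac12\omega(\xi')-\omega\bigl(\tfrac{\xi+\xi'}2\bigr)\gtrsim\min\{|\xi-\xi'|^2,|\xi-\xi'|^3\}.
\end{equation}
As $\sigma\to0$,
\begin{equation}\label{small}
r\sim\sqrt V\sigma,\qquad |Q|\sim\tfrac13\sqrt V\sigma^3,\qquad \eta\sim\tfrac13V\sigma^3,\qquad P\sim\tfrac1{45}V\sigma^6 .
\end{equation}
For $\sigma\ge1$, these four quantities are comparable to $e^\sigma$, $\sigma e^\sigma$, $e^{2\sigma}$, and $\sigma e^{2\sigma}$. Hence, for $0<\lambda\le1$,
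\begin{equation}\label{elem}
\begin{gathered}
\sigma^3\lesssim|Q|,\qquad \sigma^6\lesssim P,\qquad r\lesssim|Q|^{1/3}+|Q|,\qquad r+|Q|\lesssim\sigma+\sqrt{\sigma P},\\
\eta\lesssim\lambda^2\sigma+\lambda^{-3}P,\qquad |Q|^{3/2}\lesssim\lambda^{7/2}\sigma+\lambda^{-3/2}P .
\end{gathered}
\end{equation}
A prime on these functions means evaluation at a second vector $\xi'$ and the same $V$.

\begin{lemma}\label{twopoint}
Let $G=(Q-Q')\cdot(\xi-\xi')-(\eta-\eta')(\sigma-\sigma')$ and $\sigma_*=\max\{\sigma,\sigma'\}$. Then
\[
0\le(Q-Q')\cdot\xi-(\eta-\eta')\sigma\le G,\qquad |\eta-\eta'|\lesssim(1+r+r')|Q-Q'|,
\]
and, with the convention $0/0=0$,
\[
|Q-Q'|^2\le\Theta G,\qquad \Theta=\Bigl(1+\frac{|\sigma-\sigma'|}{\sigma+\sigma'}\Bigr)(3+C\sigma_*).
\]
\end{lemma}
\begin{proof}
Let $Q_0(t)=t\cosh t-\sinh t$ and $j(t)=\sinh t/t$. Then $\eta=V\int_0^\sigma j\,dQ_0$, which gives the bound on $\eta-\eta'$. It also gives
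\[
(Q-Q')\cdot\xi-(\eta-\eta')\sigma=V\sigma\int_{\sigma'}^\sigma\bigl(j(\sigma)-j(t)\bigr)\,dQ_0(t)+|Q'|r(1-\nu\cdot\nu').
\]
The quantity $G$ is the sum of this expression and the one with $\xi$ and $\xi'$ exchanged. For some $C\ge1$, we have $dj/dQ_0=(t\coth t-1)/t^3\ge1/(t(3+Ct))$. The integral is therefore at least
\[
\frac{(Q_0(\sigma)-Q_0(\sigma'))^2}{2\sigma_*(3+C\sigma_*)} .
\]
Also $2|Q||Q'|\le\sigma_*(|Q'|r+|Q|r')$, because $|Q|\le\sigma r$. The claims follow from the identity $|Q-Q'|^2=(|Q|-|Q'|)^2+2|Q||Q'|(1-\nu\cdot\nu')$.
\end{proof}

We use two results from the literature.

\smallskip\noindent\emph{The div--curl lemma} \cite{CDM}. Let $X_n\rightharpoonup X$ and $Y_n\rightharpoonup Y$ in $L^2$ on a bounded Lipschitz domain, with $X_n\cdot Y_n$ equi-integrable. If $\dv X_n$ and $\curl Y_n$ converge in the dual of $W^{1,\infty}_0$, then $X_n\cdot Y_n\rightharpoonup X\cdot Y$.

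\smallskip\noindent\emph{$\Gamma$-compactness} \cite{DMM,DM}. Let $\mathcal X$ be the set of integrands $\mathsf f(x,\xi)$ that are measurable in $x$, convex in $\xi$, and satisfy $C^{-1}|\xi|^2\le\mathsf f\le C(1+|\xi|^2)$. Then $\mathcal X$ is a compact metric space under $\Gamma(L^2)$-convergence of the integral functionals on all bounded open sets. Convergence in $L^1_\loc$ for each $\xi$ implies convergence in $\mathcal X$. Convergence in $\mathcal X$ implies $\Gamma$-convergence of the Dirichlet problems on a disc with a fixed $L^2$ source term. We write $\mathcal X_0$ for the closed subset of integrands independent of $x$.

\section{Analysis of an auxiliary minimization problem}\label{S3}
Throughout this section, $U:\R^2\to\K$ is smooth. Fix a radial mollifier $\rho\ge0$ supported in $D_1$ with $\rho(0)>0$, and set $\rho_\delta=\delta^{-2}\rho(\cdot/\delta)$. Let $\theta$ range over a compact subset of $\R\setminus\{0\}$. Let $\varphi$ be a smooth function and $Z$ a smooth vector field, both supported in a compact set $\mathcal A\subset\R^2\setminus\{0\}$ and of norm at most one in $W^{1,\infty}$. Constants may depend on these two compact sets. For small $s\ge0$ and $\delta>0$, put
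\[
\mu=1+s\varphi,\qquad \omega^\mu(\xi)=\mu W(\xi/\mu,V)-v\cdot\xi,
\]
and consider on $W^{1,1}(\R^2)\cap H^1(\R^2)$ the strictly convex functional
\begin{equation}\label{F}
\mathcal F(\beta)=\int\omega^\mu(\nabla\beta)+(s\dv Z-2\pi\theta\rho_\delta)\beta\,dx .
\end{equation}
As in \eqref{convex}, $\omega^\mu\gtrsim r+r^2$. Let $N_\delta\in H^1_0(D_R)$ solve $-\Delta N_\delta=2\pi\rho_\delta$, and let $N_0=\log(R/|x|)$.

We call a continuous, compactly supported function $\beta$ \emph{simple} if $\{\beta>a\}$ is connected for $a<0$ and has a finite number $\chi(a)$ of components for $a>0$. For $a<0$, we then set $\chi(a)=-1$ if $a>\min\beta$ and $\chi(a)=0$ otherwise.

\begin{proposition}\label{min}
For $R$ large and $s$, $\delta$ small, independently of $U$, the functional $\mathcal F$ has a unique minimizer $\beta_{\delta,s}$. It is simple and supported in $D_{R-1}$. In $D_R$,
\begin{equation}\label{W1q}
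\beta_{\delta,s}=\theta N_\delta+w_{\delta,s},\qquad \|w_{\delta,s}\|_{W^{1,q}}\le C_q .
\end{equation}
Furthermore,
\begin{equation}\label{chi}
\int_\R\chi(a)\,da\le\beta_{\delta,s}(0)+C\delta^{1/4}.
\end{equation}
\end{proposition}
\begin{proof}
Let first $\theta>0$. We minimize over $H^1_0(D_{R'})$ for a large $R'$ and extend the minimizer $\beta$ by zero. Since $\omega^\mu-r^2/(2\mu)$ is Lipschitz in $\xi$,
\begin{equation}\label{EL}
-\dv(\mu^{-1}\nabla\beta+Y)=2\pi\theta\rho_\delta\quad\text{in }D_{R'},\qquad |Y|\le C .
\end{equation}
In particular, $\beta$ is continuous.

\step{Components} Let $E$ be a bounded component of $\{\beta>a\}$ or of $\{\beta<a\}$, and let $e=|\beta-a|1_E$. Sobolev's inequality gives $\|e\|_{L^2}\le\int_E|\nabla\beta|$. Compare $\beta$ with the function obtained by setting it equal to $a$ on $E$. For small $s$, the term containing $Z$ is absorbed, and
\[
\int_E|\nabla\beta|\le\pm C\int\rho_\delta e ,
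\]
with the plus sign for superlevel sets. Thus sublevel sets have no bounded components, so $\beta\ge0$. For superlevel sets, we obtain $\|\rho_\delta1_E\|_{L^2}\gtrsim1$, and hence
\begin{equation}\label{area}
|E\cap D_\delta|\gtrsim\delta^4 .
\end{equation}

\step{Support and regularity} Comparison with $(\beta-a)_+$ gives $\int|\nabla\min\{\beta,a\}|\lesssim a$ for $a>0$. If $\beta(x)>a$, then by \eqref{area} a path in $\{\beta>a\}$ joins $x$ to $D_\delta$. Integration along the lines orthogonal to $x$ yields
\[
\int|\nabla\min\{\beta,a\}|\ge2a(|x|-\delta).
\]
So $\beta$ is supported in a disc $D_{R-1}$ that does not depend on $R'$. By density, it minimizes $\mathcal F$ on the whole space. Since $\mu$ is uniformly Lipschitz and equals one near the origin, \eqref{W1q} follows from the $W^{1,q}$ estimate for \eqref{EL} in $D_R$.

\step{Counting components} By \eqref{W1q}, $w_{\delta,s}$ is bounded in $C^{5/6}$. In $D_\delta$, the function $N_\delta$ decreases radially with slope $\gtrsim|x|/\delta^2$. For $x\in D_\delta$, let $d(x)=\beta(x)-\min_{[0,x]}\beta$. Then
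\[
d(x)\le\max_{0\le l\le|x|}\bigl(Cl^{5/6}-C^{-1}\delta^{-2}|x|\,l\bigr)\lesssim\min\{|x|^{5/6},\delta^{10}|x|^{-5}\}.
\]
Splitting at $|x|=\delta^{3/2}$ gives $\int_{D_\delta}d\lesssim\delta^{17/4}$. If $x\in D_\delta$ lies in a component of $\{\beta>a\}$ that misses the origin, then $\beta(x)-d(x)\le a<\beta(x)$. By \eqref{area}, the number of such components, integrated over $a$, is at most $C\delta^{-4}\int_{D_\delta}d$. The component containing the origin contributes $\beta(0)$. This proves \eqref{chi}.

For $\theta<0$, we change the signs of $\beta$, $v$, $Z$, and $\theta$. Then $\beta\le0$ and its superlevel sets have no bounded components. Thus $\beta$ is simple and $\int\chi=\min\beta\le\beta(0)$.
\end{proof}

We next remove the parameters $\delta$ and $s$. For $\delta\ge0$ and $w\in H^1_0(D_R)$, define
\[
\mathcal I_\delta(w)=\int_{D_R}\tfrac12|\nabla w|^2+\tilde\omega(\theta\nabla N_\delta+\nabla w)\,dx,\qquad \tilde\omega=\omega-\tfrac12r^2 .
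\]
If $s=0$ and $\delta>0$, then
\begin{equation}\label{renorm}
\mathcal F(\theta N_\delta+w)=\mathcal I_\delta(w)-\pi\theta^2\int\rho_\delta N_\delta .
\end{equation}
Let $w$ minimize $\mathcal I_0$. We set $I[U,\theta]=\mathcal I_0(w)$ and $\beta[U,\theta]=\theta N_0+w$, extended by zero.

\begin{proposition}\label{stab}
We have $|I[U,\theta]|\le C_R|\theta|$ for all $\theta$, and $|\min\mathcal I_\delta-I[U,\theta]|\lesssim\delta$. The following hold uniformly in $U$, $\varphi$, $Z$, and locally uniformly in $\theta\ne0$.
\begin{itemize}
\item[(i)] $w_{\delta,s}\to w$ in $W^{1,q}(D_R)$ as $(\delta,s)\to0$.
\item[(ii)] $\xi=\nabla\beta[U,\theta]$ is continuous in $\theta$ with values in $L^q_\loc(\R^2\setminus\{0\})$.
\item[(iii)] $\xi(\cdot+h)-\xi\to0$ in this space as $|h|+\|U(\cdot+h)-U\|_{L^2(D_R)}\to0$.
\end{itemize}
\end{proposition}
\begin{proof}
As $\tilde\omega$ is Lipschitz, changing the field $\theta\nabla N_\delta$ changes $\mathcal I_\delta$ by at most a constant times the $L^1$ norm of the difference. This gives the first two bounds, since the minimum is zero at $\theta=0$ and $\|\nabla N_\delta-\nabla N_0\|_{L^1}\lesssim\delta$.

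By \eqref{convex}, almost minimizers of $\mathcal I_0$ are close to $w$ in $W^{1,1}$. If they are bounded in every $W^{1,q}$, they are close in every $W^{1,q}$. On such bounded sets, $s$ changes $\mathcal F(\theta N_\delta+\cdot)$ by $O(s)$. This proves (i) and (ii). The translate $\beta(\cdot+h)$ solves the same problem with coefficients $U(\cdot+h)$ and with the pole of the Green's function $N_0$ moved to $-h$. Since $|\partial_U\omega|\lesssim r$ and $\nabla N_0\in L^{3/2}$, the same argument proves (iii).
\end{proof}

By (i), $\beta[U,\theta]$ does not depend on the choice of the large radius $R$, and
\begin{equation}\label{scaling}
\beta[U,\Lambda\theta](\Lambda x)=\Lambda\,\beta[U(\Lambda\,\cdot),\theta](x),\qquad\Lambda>0 .
\end{equation}
Our bounds on $\nabla\beta$ are therefore uniform under dilations of $(x,\theta)$.

\section{Uniform bounds for the action}\label{S4}
Let now $U$ be a smooth $\K$-valued solution of \eqref{sys} on $[\tau_1,\tau_2]\times\R^2$ that is constant for large $|x|$. Let $\varphi$ and $Z$ depend smoothly on $\tau$ and be supported in $(\tau_1,\tau_2)\times\mathcal A$. In this section, $\sigma$, $\eta$, $Q$, and the derivatives of $W$ are evaluated at $\xi/\mu$, where $\xi=\nabla\beta$, while $r=|\xi|$.

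\begin{lemma}\label{flow}
Let $\beta_0$ be simple and belong to every $W^{1,q}$. Let $\beta$ solve
\begin{equation}\label{HJ}
\beta_\tau=\mu\sigma+\eps\Delta\beta\quad(\tau>\tau_*),\qquad\beta(\tau_*)=\beta_0 .
\end{equation}
Then the upper right derivative of $\int\omega^\mu(\nabla\beta)\,dx$ at $\tau_*$ is at most
\[
2\pi\int\chi(a)\,da+\int Q\cdot\nabla\mu-\eta(\mu_\tau-\eps\Delta\mu)+C|F|r\,dx .
\]
\end{lemma}
\begin{proof}
The nonlinearity in \eqref{HJ} is Lipschitz in $\xi$ and vanishes at $\xi=0$. By Duhamel's formula, there is a solution that is continuous in $\tau\ge\tau_*$ with values in every $W^{1,q}$. It decays exponentially in $x$. Parabolic $L^q$ estimates, applied to $\beta$ and then to $\xi$, show that $\xi_\tau$ and $\nabla^2\xi$ lie in exponentially weighted $L^q$ spaces for $\tau>\tau_*$. In particular, $\beta(\tau)\in C^2$.

\step{Inviscid terms} The partial derivatives of $\omega^\mu$ with respect to $\xi$, $\mu$, $V$, and $v$ are $W_\xi-v$, $-\eta$, $\mu\sigma/2$, and $-\xi$. Differentiating the relation $r/\mu=\sqrt V\sinh\sigma$ gives
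\[
W_\xi\cdot\nabla(\mu\sigma)=\nu\cdot\nabla r-\tfrac12\xi\cdot\nabla\log V+Q\cdot\nabla\mu .
\]
Let $\kappa=-\dv\nu$ be the curvature of the level curves, so that $\nu\cdot\nabla r=\dv\xi+r\kappa$. By \eqref{sys} and \eqref{HJ}, almost everywhere,
\begin{align*}
\partial_\tau\omega^\mu={}&\dv(\xi-\mu\sigma v)+r\kappa+Q\cdot\nabla\mu-\eta(\mu_\tau-\eps\Delta\mu)+\partial_U\omega^\mu\cdot F\\
&+\eps\bigl(\partial_{(\xi,\mu)}\omega^\mu\cdot\Delta(\xi,\mu)-\partial_U\omega^\mu\cdot\Delta U\bigr).
\end{align*}
Here $r\kappa=0$ on $\{\xi=0\}$, where the derivatives of $\xi$ vanish almost everywhere. Note that $|\partial_U\omega^\mu|\lesssim r$.

\step{Viscous terms} When the last line is integrated by parts, the mixed second derivatives cancel. The function $\omega^\mu$ is concave in $U$ and jointly convex in $(\xi,\mu)$. Its Hessian in $(\xi,\mu)$ contributes
\[
\sum_i\mu\,W_{\xi\xi}\bigl[\partial_i(\xi/\mu),\partial_i(\xi/\mu)\bigr]\ge\sqrt V\,r|\nabla\nu|^2\ge\sqrt{\underline\alpha}\,r\kappa^2 .
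\]
The integral of the last line is thus at most $-\eps'\int r\kappa^2$, where $\eps'=\eps\sqrt{\underline\alpha}$. To justify this at $\xi=0$, replace $W(r)$ by $W(\sqrt{r^2+\iota^2})-W(\iota)$. This function is smooth and has the same convexity properties, and Fatou's lemma applies as $\iota\to0$.

\step{The curvature term} The remaining integrals are continuous at $\tau_*$. It therefore suffices to show that, along any sequence $\tau\downarrow\tau_*$,
\begin{equation}\label{GB}
\limsup\int r(\kappa-\eps'\kappa^2)\,dx\le2\pi\int\chi(a)\,da .
\end{equation}
By Sard's theorem, almost every $a\ne0$ is a regular value of all these $\beta(\tau)$ and satisfies $|\{\beta_0=a\}|=0$. Fix such an $a$ and choose a point in each component of $\{\beta_0>a\}$. Let $E_\tau$ be the union of the components of $\{\beta(\tau)>a\}$ that contain a chosen point. Since $\beta(\tau)\to\beta_0$ uniformly, $E_\tau\to\{\beta_0>a\}$ locally in measure.

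For $\tau$ near $\tau_*$, we have $\int_{\partial E_\tau}\kappa\le2\pi\chi(a)$. Indeed, the outer boundary of a bounded component contributes $2\pi$, and each hole contributes $-2\pi$. For $a<0$, the set $E_\tau$ is connected and unbounded, and it has a hole if $a>\min\beta_0$.

Since $\kappa-\eps'\kappa^2-1/\eps'\le0$, we may discard the other level curves. Lower semicontinuity of the perimeter then gives
\[
\limsup\int_{\{\beta(\tau)=a\}}\Bigl(\kappa-\eps'\kappa^2-\frac1{\eps'}\Bigr)\le2\pi\chi(a)-\frac1{\eps'}\Per\{\beta_0>a\}.
\]
We integrate in $a$, using Fatou's lemma and the coarea formula. The terms with $1/\eps'$ cancel because $\beta(\tau)\to\beta_0$ in $W^{1,1}$. This proves \eqref{GB}.
\end{proof}

\begin{proposition}\label{action}
Let $\theta=\tau-\tau_0$, where $\tau_0\notin[\tau_1,\tau_2]$. There is a number $c_R$ such that
\begin{align*}
\Bigl[I[U(\tau),\theta]\Bigr]_{\tau_1}^{\tau_2}\le{}&\int_{\tau_1}^{\tau_2}2\pi\theta\Bigl(c_R-\log|\theta|+\frac12\int\rho_\delta\log V\,dx\Bigr)d\tau+s\mathcal R\\
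&+o_\delta(1)+C_\delta\bigl(\eps+\|F\|_{L^2((\tau_1,\tau_2)\times D_R)}\bigr).
\end{align*}
Here $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $U$, $\eps$, $s$, $\varphi$, $Z$, and
\[
\mathcal R=\iint Q\cdot\nabla\varphi-\eta(\varphi_\tau-\eps\Delta\varphi)+\mu\sigma\dv Z-\xi\cdot(Z_\tau+\eps\Delta Z)\,dx\,d\tau
\]
is evaluated on the minimizers $\beta_{\delta,s}(\tau)$.
\end{proposition}
\begin{proof}
Let $j(\tau)=\min\mathcal F+\pi\theta^2\int\rho_\delta N_\delta$. This function is continuous. By \eqref{renorm}, it equals $I+O(\delta)$ at $\tau_1$ and $\tau_2$. At any time, we start \eqref{HJ} from the minimizer $\beta=\beta_{\delta,s}$ and use the solution as a competitor at later times.

We apply Lemma~\ref{flow} and \eqref{chi}, and differentiate the linear terms of \eqref{F}. The terms containing $\varphi$ and $Z$ give the integrand of $s\mathcal R$. Those containing $F$ and $\eps\Delta\rho_\delta$ give the last term of the claim. The rest of the bound for the upper right derivative of $j$ is
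\[
2\pi\Bigl(\beta(0)-\int\rho_\delta\beta+\theta\int\rho_\delta N_\delta-\theta\int\rho_\delta\sigma\Bigr)+C\delta^{1/4}
=2\pi\theta\Bigl(N_\delta(0)-\int\rho_\delta\sigma\Bigr)+o_\delta(1),
\]
where we used \eqref{W1q}.

In $D_\delta$, we have $\sigma=\log(r+\sqrt{V+r^2})-\frac12\log V$. The set
\[
\{|x|<\delta^{5/4}\}\cup\{|\nabla w_{\delta,s}|>\delta^{-1/2}\}
\]
has $\rho_\delta\,dx$-measure $O(\delta^{1/2})$. Outside it, $|\nabla N_\delta|\gtrsim\delta^{-3/4}$, so the first logarithm equals $\log(2|\theta\nabla N_\delta|)+O(\delta^{1/4})$. Both logarithms are $O(|\log\delta|)$ in $L^2(\rho_\delta\,dx)$. Hence
\[
\int\rho_\delta\sigma=\log|\theta|+\int\rho_\delta\log(2|\nabla N_\delta|)-\frac12\int\rho_\delta\log V+o_\delta(1).
\]
By scaling, $c_R=N_\delta(0)-\int\rho_\delta\log(2|\nabla N_\delta|)$ is independent of $\delta$. Integration in $\tau$ completes the proof.
\end{proof}

\section{Nonlocal entropies}\label{S5}
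Suppose that compactness fails. We first magnify the solutions around a typical point.

\begin{proposition}\label{blowup}
Consider smooth $\K$-valued solutions $U^n$ of \eqref{sys} on an open set, with $\eps_n\to0$ and $F^n$ bounded in $L^2_\loc$. Assume that $V^n$ has no subsequence converging in $L^1_\loc$. Then there is another sequence of smooth $\K$-valued solutions, again denoted by $U^n$, each defined on $\R\times\R^2$ and constant outside a compact set, such that:
\begin{itemize}
\item[(a)] $\eps_n\to0$, and $F^n\to0$ in $L^2_\loc$;
\item[(b)] $V^n$ generates a Young measure $\mathsf P$ that is independent of $(\tau,x)$ and is not a Dirac mass;
\item[(c)] for all $\tau$ in a set $\mathcal T$ of full measure, the integrands $\omega^n_\tau(x,\xi)=\omega(\xi,U^n(\tau,x))$ satisfy $\dist(\omega^n_\tau,\mathcal X_0)\to0$.
\end{itemize}
\end{proposition}
\begin{proof}
A subsequence of $V^n$ generates a Young measure $\mathsf P_z$, $z=(\tau,x)$, which is not a Dirac mass on a subset of positive measure of some closed cube in the domain. Outside a neighborhood of this cube, we interpolate $U^n$ to a constant state. This is possible since $\K$ is convex.

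For $\mathsf f\in\mathcal X$, let $T_{x_0,l}\mathsf f=\mathsf f(x_0+l\,\cdot,\cdot)$. Let $d_l(\mathsf f)$ be the integral of $\dist(T_{x_0,l}\mathsf f,\mathcal X_0)$ over $x_0$ in the base of the cube. The functions $d_l$ are continuous and uniformly bounded on $\mathcal X$. They tend to zero pointwise as $l\to0$, by Lebesgue's differentiation theorem.

Take a bounded time interval containing that of the cube in its interior. Along a subsequence, the images of Lebesgue measure on it under $\tau\mapsto\omega^n_\tau$ converge weakly on the compact space $\mathcal X$. Dominated convergence gives $\lim_{l\to0}\lim_n\int d_l(\omega^n_\tau)\,d\tau=0$.

Let $(\psi_i)$ be a sequence of test functions that is dense in $L^1(\R^3)$. For $z_0=(\tau_0,x_0)$ in the cube, put
\begin{align*}
e^j_{n,l}(z_0)={}&\int_{-j}^j\dist(T_{x_0,l}\,\omega^n_{\tau_0+l\tau},\mathcal X_0)\,d\tau+l^2\int_{|z|<j}|F^n(z_0+lz)|^2dz\\
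&+\sum_{i,i'\le j}\Bigl|\int\psi_i(z)\Bigl(V^n(z_0+lz)^{i'}-\int V^{i'}d\mathsf P_{z_0}\Bigr)dz\Bigr| .
\end{align*}
For each $j$, we have $\lim_{l\to0}\limsup_n\int e^j_{n,l}\,dz_0=0$. Choose $l_j\le j^{-2}$ and then $n_j$ so that this integral and $\eps_{n_j}/l_j$ are below $2^{-j}$. Then $e^j_{n_j,l_j}(z_0)\to0$ for almost every $z_0$. Take such a point at which $\mathsf P_{z_0}$ is not a Dirac mass. A subsequence of $U^{n_j}(z_0+l_j\,\cdot)$ has the required properties.
\end{proof}

We fix such a sequence and set $\beta^n(\tau,x,\theta)=\beta[U^n(\tau),\theta](x)$ and $\xi^n=\nabla\beta^n$. The functions $\sigma^n$, $\eta^n$, and $Q^n$ are evaluated at $(\xi^n,V^n)$. The next result rests on a comparison of expanding fronts ($\theta>0$) with contracting ones ($\theta<0$), which shows that no action is lost in the limit.

\begin{proposition}\label{entropy}
For $\tau\in\mathcal T$ and $\theta,\Lambda>0$,
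\begin{equation}\label{hom}
\beta^n(\tau,\Lambda\,\cdot,\Lambda\theta)-\Lambda\beta^n(\tau,\cdot,\theta)\to0\quad\text{in }L^2(\R^2).
\end{equation}
For every $\tau_0$, the restrictions to $\theta=\tau-\tau_0$ satisfy
\begin{equation}\label{cons}
\partial_\tau\eta^n-\dv Q^n\to0,\qquad\partial_\tau\xi^n-\nabla\sigma^n\to0
\end{equation}
in the dual of $W^{1,\infty}_0$, locally in $\{\tau>\tau_0,\ x\ne0\}$.
\end{proposition}
\begin{proof}
\step{Symmetries} Let $\tau\in\mathcal T$, $s=0$, and $\delta>0$. Every subsequence has a further subsequence along which $\omega^n_\tau$ converges to some $\overline W\in\mathcal X_0$. Then $\mathcal F$ $\Gamma$-converges on $H^1_0(D_R)$, for every $R$, to
\[
\int\overline W(\nabla\beta)-2\pi\theta\rho_\delta\beta\,dx .
\]
So the minima converge. A recovery sequence for any minimizer of the limit is almost minimizing. By \eqref{convex}, the limit minimizer is therefore unique and is the limit of the minimizers.

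The map $\beta\mapsto\Lambda\beta(\cdot/\Lambda)$ takes the limit problem with data $(\theta,\delta,R)$ to that with data $(\Lambda\theta,\Lambda\delta,\Lambda R)$. The map $\beta\mapsto-\beta(-\,\cdot)$ changes the sign of $\theta$ and preserves the value of the functional. Letting $\delta\to0$ by Proposition~\ref{stab}, we obtain \eqref{hom} and
\begin{equation}\label{even}
I[U^n(\tau),\theta]-I[U^n(\tau),-\theta]\to0 .
\end{equation}

\step{No loss of action} Fix a bounded range of $\theta$ and a radius $R$ that is large enough for it. Define the even function
\[
I_*(\theta)=\int_0^\theta2\pi a\Bigl(c_R-\log|a|+\frac12\int\log V\,d\mathsf P\Bigr)da
\]
and the defect $e_n(\tau,\theta)=I[U^n(\tau),\theta]-I_*(\theta)$. In Proposition~\ref{action} with $s=0$, let $n\to\infty$ and then $\delta\to0$. This gives
\[
\limsup_n\,\bigl[e_n(\tau,\tau-\tau_0)\bigr]_{\tau_1}^{\tau_2}\le0\qquad\text{if }\tau_0\notin[\tau_1,\tau_2].
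\]
As $\theta\to0$, $e_n(\tau,\theta)\to0$ uniformly in $n$ and $\tau$. We let $\tau_1\downarrow\tau_0$ in one case and $\tau_2\uparrow\tau_0$ in the other. For all $\tau$ and $\theta>0$, we find
\[
\limsup_ne_n(\tau,\theta)\le0\le\liminf_ne_n(\tau,-\theta).
\]
Together with \eqref{even}, this shows that $e_n(\tau,\theta)\to0$ for $\tau\in\mathcal T$.

\step{First variation} Take $\tau_0<\tau_1<\tau_2$ with $\tau_1,\tau_2\in\mathcal T$. Let $\varphi^n$ and $Z^n$ be smooth, supported in $(\tau_1,\tau_2)\times\mathcal A$, and of norm at most one in $W^{1,\infty}(\R^3)$. Assume for now that $\eps_n\|\Delta(\varphi^n,Z^n)\|_{L^\infty}\to0$. Proposition~\ref{action} and the previous step give
\[
s\liminf_n\mathcal R\ge-o_\delta(1).
\]
We let $\delta\to0$, divide by $s$, and let $s\to0$, using Proposition~\ref{stab}(i). The same applies to $(-\varphi^n,-Z^n)$. Hence
\begin{equation}\label{tested}
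\iint Q^n\cdot\nabla\varphi^n-\eta^n\varphi^n_\tau+\sigma^n\dv Z^n-\xi^n\cdot Z^n_\tau\,dx\,d\tau\to0 .
\end{equation}

It remains to remove the assumption on the Laplacians. It holds after mollifying $\varphi^n$ and $Z^n$ in $x$ at the scale $\eps_n^{3/4}$. Since $\sqrt{\eps_n}\,\nabla U^n$ is bounded in $L^2_\loc$, translations of this size change $U^n$ by $o(1)$ in $L^2_\loc$. By Proposition~\ref{stab}(iii), they change $\xi^n$, $\sigma^n$, $\eta^n$, and $Q^n$ by $o(1)$ in $L^1_\loc$. So the mollification changes \eqref{tested} by $o(1)$, and \eqref{cons} follows.
\end{proof}

We collect the consequences in terms of Young measures. Write $\mathcal O=\{(x,\theta):x\ne0,\ \theta>0\}$ and $\mathrm D=(\nabla,\partial_\theta)$.

\begin{proposition}\label{Young}
There is a function $B\ge0$ on $\mathcal O$, homogeneous of degree one and vanishing for $|x|\ge R\theta$, such that $B(\cdot,1)-N_0\in W^{1,q}(D_R)$. There are also probability laws of $(V,\xi,\xi')$, depending on $(x,\theta,\theta')$ and invariant under dilations of these parameters. Their expectations $\av{\cdot}$ have the following properties almost everywhere.
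\begin{itemize}
\item[(i)] The law of $(V,\xi)$ depends only on $(x,\theta)$, and that of $(V,\xi')$ is the same law at $(x,\theta')$. The law of $V$ is $\mathsf P$.
\item[(ii)] $\int_{D_R}\av{|\xi-\nabla N_0|^q}\,dx<\infty$ at $\theta=1$. Moreover, $\av{|\xi-\xi'|^q}\to0$ in $L^1_\loc(\mathcal O)$ as $\theta'-\theta\to0$.
\item[(iii)] $\mathrm DB=(\av\xi,\av\sigma)$, and $J=(\av Q,-\av\eta)$ is divergence free in $\mathcal O$.
\item[(iv)] $\av P=J\cdot\mathrm DB$, and $\av{Q'\cdot\xi-\eta'\sigma}=J(x,\theta')\cdot\mathrm DB(x,\theta)$. The same holds with primed and unprimed quantities exchanged.
\end{itemize}
\end{proposition}
\begin{proof}
Pass to a subsequence such that $\beta^n\rightharpoonup B(\tau,x,\theta)$ and such that $(V^n,\xi^n(\theta),\xi^n(\theta'))$ generates a Young measure with parameters $(\tau,x,\theta,\theta')$. By Proposition~\ref{stab}(ii), weak convergence also holds on each slice $\theta=\tau-\tau_0$. From \eqref{cons}, and since all functions vanish for large $|x|$, we get
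\[
(\partial_\tau+\partial_\theta)B=\av\sigma,\qquad(\partial_\tau+\partial_\theta)\av\eta=\dv\av Q .
\]
By \eqref{hom}, $B$ is homogeneous of degree one in $(x,\theta)$. Therefore
\[
\Lambda B_\tau(\tau,x,\theta)=\av\sigma(\tau,\Lambda x,\Lambda\theta)-B_\theta(\tau,x,\theta).
\]
By \eqref{scaling}, the right side stays bounded as a distribution when $\Lambda\to\infty$. So $B_\tau=0$.

Next, apply the div--curl lemma in $(x,\tau)$ to $(Q^n,-\eta^n)$ on one slice and $(\xi^n,\sigma^n)$ on the same or another slice. This gives (iv). Properties (i) and (ii) follow from the construction and Section~\ref{S3}, with bounds that are uniform in $\tau$ and under dilations.

Since $B$ is now fixed, all these relations are linear in the Young measure. We average the measure over $\tau\in(0,N)$ and take a weak limit as $N\to\infty$. This removes the dependence on $\tau$ and gives (iii). We then average in the same way over the dilations by $\Lambda$, with $\log\Lambda\in(0,N)$. The moment bounds allow us to pass to the limit both times.
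\end{proof}

\section{Reduction of the Young measure}\label{S6}
\begin{proposition}\label{reduction}
The properties in Proposition~\ref{Young} force $\mathsf P$ to be a Dirac mass.
\end{proposition}
\begin{proof}
Assume that it is not. Define the functions
\[
y=B/|x|,\qquad m=B_\theta=\av\sigma,\qquad S=\av{|Q|^{3/2}}^{2/3},
\]
which are homogeneous of degree zero. We study them as $y\to0$, that is, near the wave front. We will show that the logarithmic average of $S/y$ exceeds one, while that of $\partial_yS$ does not.

\step{Step 1: A strict inequality} By (iii) and (iv),
\begin{equation}\label{diag}
\av P+\av\eta\av\sigma\le\av{|Q|}\av r .
\end{equation}
We claim that there is $\gamma>0$ such that
\begin{equation}\label{gain}
S\ge(1+\gamma)\av{|Q|}\qquad\text{wherever }S\le\gamma .
\end{equation}
Otherwise, there are laws satisfying \eqref{diag} with $S\to0^+$ and $\av{|Q|}/S\to1$. Strict convexity of $t^{3/2}$ gives $|Q|/S\to1$ in probability. Let $\lambda=(3S)^{1/3}$. By \eqref{small}, the differences
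\[
\sigma/\lambda-V^{-1/6},\qquad r/\lambda-V^{1/3},\qquad\eta/S-V^{1/2}
\]
tend to zero in probability. By \eqref{elem}, $r/\lambda$ is uniformly integrable. So \eqref{diag} and Fatou's lemma yield $\av{V^{1/2}}\av{V^{-1/6}}\le\av{V^{1/3}}$. But $V^{1/2}$ and $V^{-1/6}$ have strictly negative covariance under $\mathsf P$. This proves \eqref{gain}.

\step{Step 2: Bounds near the front} In this step, $\theta=1$, so that $B=m+x\cdot\nabla B$. If $m=0$, then $\nabla B=0$ and hence $B=0$. Thus $m>0$ almost everywhere on $\{B>0\}$. We may therefore use the polar angle $\phi$ and $y\in(0,\infty)$ as coordinates on this set, with
\[
d\phi\,dy=m|x|^{-3}dx .
\]
Where $y>0$ is small, $|x|$ is comparable to one. By \eqref{diag} and \eqref{elem}, $\av P\lesssim m^2+m\av P$. If $m$ is small, this gives $\av P\lesssim m^2$, and then $|\nabla B|\le\av r\lesssim m$. Consequently,
\begin{equation}\label{mlower}
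m\gtrsim y\qquad\text{for small }y .
\end{equation}

By homogeneity, (iii) and (iv) become
\[
\dv\bigl(\av Q+\av\eta x\bigr)=2\av\eta,\qquad\bigl(\av Q+\av\eta x\bigr)\cdot\nabla B=\av P+B\av\eta .
\]
Testing the first equation with $(a-B)_+$ gives $\int_{B<a}\av P\le2a\int_{B<a}\av\eta$. An integration by parts gives $\int_{B<a}m\le3\int\min\{B,a\}\lesssim a$. We now use the bound for $\eta$ in \eqref{elem}, with $\lambda^3$ a large multiple of $a$, and absorb the term containing $P$. For small $a$, the result is
\[
\int_{B<a}\av P\,dx\lesssim a^{8/3}.
\]
For large $L$, introduce the average and the normalized quantities
\[
\E[\,\cdot\,]=\frac1{2\pi L}\int_{e^{-2L}}^{e^{-L}}\!\int_0^{2\pi}(\,\cdot\,)\,d\phi\,\frac{dy}y,\qquad\Pi=\frac{\av P}{my^{5/3}},\qquad z=\frac m{y^{1/3}} .
\]
Summing over dyadic ranges of $y$, and using \eqref{elem} with $\lambda=y^{1/3}$, we obtain
\begin{equation}\label{Pi}
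\E[\Pi]\lesssim1,\qquad z^5\lesssim\Pi,\qquad(S/y)^{3/2}\lesssim z(1+\Pi).
\end{equation}
In particular, $\E[(S/y)^{5/4}]\lesssim1$. Together with \eqref{mlower}, we also have $|\log z|\lesssim L+\log(1+\Pi)$ on the range of integration.

\step{Step 3: Differentiation in $\theta$} Let $\theta'=\theta+h$ with $h>0$, and let $J_h$ and $m_h$ be the difference quotients of $J$ and $B$ in $\theta$. We let $h\to0$ along a sequence for which (iv) holds. By (iv) and Lemma~\ref{twopoint},
\begin{equation}\label{Gh}
G_h:=h^{-2}\av G=J_h\cdot\mathrm Dm_h\ge0,\qquad|J_h\cdot\mathrm DB|\le hG_h .
\end{equation}
The lemma also gives $|J_h|\le\Xi_h\sqrt{G_h}$, with $\Xi_h$ bounded in every $L^q_\loc(\mathcal O)$. Since $J_h$ is divergence free, every cutoff function $\psi$ satisfies
\[
\int\psi^2G_h=-2\int\psi\,m_hJ_h\cdot\mathrm D\psi .
\]
So $G_h$ is bounded in $L^1_\loc$, and we may assume that $\sqrt{G_h}\rightharpoonup\mathsf g$ in $L^2_\loc$. It follows that $J_h\rightharpoonup J_\theta$ in $L^{3/2}_\loc$. The field $J_\theta$ is divergence free, and \eqref{Gh} gives
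\begin{equation}\label{tangent}
J_\theta\cdot\mathrm DB=0 .
\end{equation}

Next, $|\sigma-\sigma'|/(\sigma+\sigma')\to0$ in probability, locally in measure on $\mathcal O$. On the event $\{\sigma>0\}$, this follows from (ii). The event $\{\sigma=0<\sigma'\}$ has probability
\[
\operatorname{Prob}(\sigma'>0)-\operatorname{Prob}(\sigma>0)+\operatorname{Prob}(\sigma'=0<\sigma),
\]
which tends to zero in $L^1_\loc$ by (i), (ii), and the continuity of translations. Hence $\av{\Theta^3}^{1/3}$ converges in every $L^q_\loc$ to
\[
\av{(3+C\sigma)^3}^{1/3}\le3\Upsilon^2,\qquad\text{where }\Upsilon^2=1+C'S^{1/3}.
\]
By H\"older's inequality, $\av{|Q-Q'|^{3/2}}^{4/3}\le\av{\Theta^3}^{1/3}\av G$. Thus $|\av Q_\theta|$ and $|S_\theta|$ are both at most $\sqrt3\,\Upsilon\mathsf g$. On functions of degree zero, $\partial_\theta=(m/|x|)\partial_y$. We conclude that
\begin{equation}\label{A}
A:=\Upsilon^{-1}\max\{|\partial_y\av Q|,|\partial_yS|\}\le\sqrt3\,|x|\,\mathsf g/m .
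\end{equation}

\step{Step 4: The total flux} Fix $0\le\psi_0\in C_c^\infty(1,2)$ with integral one. For $H$ homogeneous of degree zero,
\begin{equation}\label{cov}
\int_{\mathcal O}H\,\psi_0(B)\,\frac m{|x|^2}\,dx\,d\theta=\iint H\,d\phi\,\frac{dy}y .
\end{equation}
We test the divergence-free field $J_\theta$ with $\psi_0(B)\psi_1(y)$, where $\psi_1\in C_c^\infty(0,\infty)$. By \eqref{tangent} and \eqref{cov}, the function
\[
\Phi(y)=-\frac1{2\pi}\int_0^{2\pi}\av Q\cdot\frac x{|x|}\,d\phi
\]
satisfies $\int\Phi'\psi_1'\,dy=0$. So $\Phi$ is affine. It is in fact linear, because $\E[S/y]\lesssim1$ for all large $L$.

We read off the slope near the pole, at $\theta=1$. Consider an annulus on which $|x|$ is comparable to $l$, and let $l\to0$. By (ii), $|x|\xi+x/|x|\to0$ in $q$th mean over the annulus. Recall that $Q=(\sigma\coth\sigma-1)\xi$. It follows that, in the same sense,
\[
\frac B{|\log l|}\to1,\qquad\frac m{|\log l|}\to1,\qquad\frac{\av Q}y+\frac x{|x|}\to0 ,
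\]
the first convergence being uniform. Since $d\phi\,dy/y=m\,dx/(B|x|^2)$, we find $\Phi(y)=y$.

Let $0\le\zeta\in C_c^\infty(1,2)$ satisfy $\int\zeta^2=1$. From now on, $\zeta$ is evaluated at $-L^{-1}\log y$, so that $\E[\zeta^2]=1$. By \eqref{Pi}, the set $\{S>\gamma\}$ contributes $o(1)$ to $\E[S/y]$. Therefore \eqref{gain} and $\Phi(y)=y$ imply
\begin{equation}\label{lower}
\liminf_{L\to\infty}\E[\zeta^2S/y]\ge1+\gamma .
\end{equation}

\step{Step 5: A logarithmic energy estimate} Let $X\in C^1(\R)$ satisfy $X(0)=0$ and $0\le X'\le1$, with $X'$ compactly supported. Put $\psi=\psi_0(B)\zeta^2$. We test $J_h$ with $\psi X(\log z_h)$, where $z_h=m_hy^{-1/3}$. By \eqref{Gh},
\[
\int\psi X'(\log z_h)\Bigl(\frac{3G_h}{m_h}-J_h\cdot\mathrm D\log y\Bigr)+3X(\log z_h)\,J_h\cdot\mathrm D\psi=0 .
\]
We let $h\to0$. The weight multiplying $G_h$ is bounded and converges almost everywhere along a subsequence, so that term is lower semicontinuous. In the other terms, \eqref{tangent} leaves only the derivatives that fall on $|x|$. By \eqref{A} and \eqref{cov},
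\begin{equation}\label{log}
\E\bigl[\zeta^2X'(\log z)A^2\bigr]\le\E\Bigl[\Upsilon A\Bigl(\zeta^2X'(\log z)+\frac CL\zeta\,|X(\log z)|\Bigr)\Bigr].
\end{equation}
Note that $\E[\zeta^2A^2]$ is finite by \eqref{mlower} and \eqref{A}. Note also that $\E[\Upsilon^4-1]\to0$ as $L\to\infty$, by \eqref{Pi}.

We first let $X$ tend to the identity. The Cauchy--Schwarz inequality and the bound on $|\log z|$ from Step 2 give
\begin{equation}\label{crude}
\E[\zeta^2A^2]\lesssim1\qquad\text{uniformly in }L .
\end{equation}
We then keep $X$ fixed. The last term in \eqref{log} is now $O(1/L)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{sharp}
\limsup_{L\to\infty}\E\bigl[\zeta^2X'(\log z)A^2\bigr]\le1 .
\end{equation}

\step{Step 6: The contradiction} Let $\Sigma=\{S/y>\gamma/2\}$. We have
\[
y\,\partial_y(S/y-\gamma/2)_+=(\partial_yS-S/y)1_\Sigma .
\]
Multiply by $\zeta^2$ and average. After an integration by parts, the left side is $O(1/L)$. By \eqref{lower},
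\[
1+\gamma/2\le\liminf_{L\to\infty}\E[\zeta^2\Upsilon A\,1_\Sigma].
\]
Fix $K>0$. By \eqref{Pi}, on $\Sigma\cap\{\Pi\le K\}$ the function $\log z$ stays in a bounded interval that does not depend on $L$. Choose $X$ with $X'=1$ on this interval. By \eqref{sharp}, this set contributes at most $1+o(1)$. By \eqref{crude} and \eqref{Pi}, the set $\{\Pi>K\}$ contributes at most $CK^{-1/2}+o(1)$. So $\gamma/2\le CK^{-1/2}$ for every $K$, which is impossible.
\end{proof}

\section{The inviscid limit}\label{S7}
We can now return to the acoustic variables.

\begin{theorem}\label{main}
Let $\mathcal U\subset\R\times\R^2$ be open, let $k\ne0$, and let $b_n\to0^+$. Let $(p_n,u_n)$ be smooth solutions of \eqref{model} in $\mathcal U$ with $b=b_n$ and with sources $(f_n,g_n)$ bounded in $L^2_\loc(\mathcal U)$. Assume that \eqref{H} holds with constants independent of $n$. Then a subsequence of $p_n$ converges strongly in $L^q_\loc(\mathcal U)$ for all $q<\infty$.

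If in addition $\curl u_n=0$, then $u_n$ also converges strongly along a subsequence. The limit is an entropy solution: in the sense of distributions,
\[
\varrho(p)_t+c\dv u=f,\qquad u_t+c\nabla p=g,\qquad\mathcal E_t+c\dv(pu)\le pf+u\cdot g,
\]
where $(f,g)$ is the weak limit of the sources along that subsequence.
\end{theorem}
\begin{proof}
If $V^n=\alpha(p_n)$ had no subsequence converging in $L^1_\loc$, then Propositions~\ref{blowup}, \ref{Young}, and~\ref{reduction} would contradict each other. By \eqref{H}, convergence of $V^n$ in $L^1_\loc$ implies that of $p_n$ in every $L^q_\loc$.

By the energy estimate, $\eps_n\Delta U^n\to0$ in $H^{-1}_\loc$. So \eqref{sys} shows that $\partial_\tau v^n$ and $\dv v^n$ are precompact in $H^{-1}_\loc$. The operator $v\mapsto(\partial_\tau v,\dv v,\curl v)$ has an injective symbol. If $\curl v^n=0$, the bounded sequence $v^n$ is therefore precompact in $L^2_\loc$. We can then pass to the limit in \eqref{model} and \eqref{energy}.
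\end{proof}

\begin{remark}
If $\mathcal U=(0,T)\times\Omega$ with $\Omega$ bounded, the convergence holds in $L^q(\mathcal U)$, because the solutions are bounded. The theorem also covers axisymmetric irrotational waves in three dimensions that satisfy \eqref{H}, which is the usual geometry of focused ultrasound. Indeed, away from the axis, their radial and axial components solve \eqref{model} with lower-order terms as sources. These terms are bounded in $L^2_\loc$ by \eqref{H} and the energy estimate.
\end{remark}

Our last result concerns the torus $\mathbb T^2$, with $f=g=0$. The means of $\varrho(p)$ and $u$ are conserved. Let $E(t)$ be the integral of $\mathcal E$ minus its value for the constant state with these means. Under \eqref{H}, $E(t)$ is comparable to the squared $L^2$ distance from this state.

\begin{theorem}\label{decay}
Fix $\bar b>0$ and the constants in \eqref{H}. For every $\iota>0$, there is $T>0$ with the following property. Every smooth irrotational solution of \eqref{model} on $[0,T]\times\mathbb T^2$ that has $f=g=0$ and $0<b\le\bar b$ and satisfies \eqref{H} obeys $E(T)\le\iota$. Equivalently,
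\[
\frac b2\int_0^T\!\!\int_{\mathbb T^2}\alpha|\nabla p|^2+|\nabla u|^2\,dx\,dt\ge E(0)-\iota .
\]
The time $T$ depends neither on $b$ nor on the initial data.
\end{theorem}
\begin{proof}
Otherwise, there are solutions with $T_n\to\infty$ and $E_n(T_n)>\iota$. The functions $(p_n,u_n)(T_nt,T_nx)$ solve \eqref{model} on $(0,1)\times\R^2$ with diffusivity $b_n/T_n\to0$. By Theorem~\ref{main}, a subsequence converges strongly. Since the periods $1/T_n$ tend to zero, the rescaled conserved quantities minus their means tend weakly, and hence strongly, to zero. Therefore $\int_0^1E_n(T_nt)\,dt\to0$. But $E_n$ is nonincreasing by \eqref{energy}, so this integral exceeds $\iota$. The second formulation follows by integrating \eqref{energy}.
\end{proof}

For the linear equation ($k=0$), the corresponding decay time is of order $1/b$. The uniform decay in Theorem~\ref{decay} is thus a nonlinear effect.

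\section*{Conclusion}
We have shown that the parabolic approximation of the two-dimensional Westervelt equation with an exponential equation of state remains compact after shocks form, and that its limits are entropy solutions, as long as the amplitude bounds \eqref{H} hold. The restriction on the velocity makes the action of closed fronts positive, which controls the support and the topology of the minimizers. It remains open to derive \eqref{H} from conditions on the data, which must account for the focusing of shocks. Other equations of state, the damping in \eqref{West}, three dimensions without symmetry, and uniqueness of the limit are also left open.

\end{document}
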